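\documentclass[10pt,conference]{IEEEtran}

\usepackage{amsmath,amssymb}
\newtheorem{theorem}{\bf Theorem}
\newtheorem{proposition}{\bf Proposition}
\newtheorem{lemma}{\bf Lemma}
\newtheorem{corollary}{\bf Corollary}
\newtheorem{definition}{\bf Definition}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}

\begin{document}
\title{A sharp discrete entropy power inequality\\ for arbitrary weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Starting from the problem of scaling raised by Yu and Johnson (2009), and from the results of Tao (2010) and Liu (2026) on unweighted sums, we find the sharp asymptotic entropy power inequality for every weighted sum of i.i.d.\ discrete random variables. For nonzero complex weights $a_1,\ldots,a_n$, as $H(X)\to\infty$,
$$H\Big(\sum_i a_iX_i\Big)^{1/D}\geq H(X)^{1/D}+\gamma^{1/D}-o(1).$$
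Here $D-1$ is the transcendence degree of the ratios $a_i/a_j$, and $\gamma$ is an arithmetic height of the weights. No shape condition is placed on $X$, and $\gamma$ cannot be increased. We prove a companion theorem for dependent summands. It gives the sharp asymptotic lower bound on the size of a sum of dilates $a_1A+\cdots+a_nA$ for all weights, algebraic or not.
\end{abstract}

\section{Introduction}
The subject of this paper is the entropy of a weighted sum
$$a\cdot X=a_1X_1+\cdots+a_nX_n,$$
where $X_1,\ldots,X_n$ are independent copies of a discrete random variable $X$ with values in $\CC$. The weights $a=(a_1,\ldots,a_n)$ are fixed nonzero complex numbers, and $n\geq2$. We write $H$ for the discrete entropy, always assumed finite, and use natural logarithms.

For $u\in\ZZ_+^n$ let $|u|=\sum_iu_i$, $a^u=\prod_ia_i^{u_i}$ and $N_u=|u|!/\prod_iu_i!$. The weights will enter through two invariants.

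\begin{definition}
\label{def1}
Let $F$ be the field generated over $\QQ$ by the ratios $a_i/a_j$. The {\it dimension} $D$ of $a$ is one plus the transcendence degree of $F$. For $p\in\{1,2\}$ and $R\geq1$ let
$$\Gamma_k(R)=\Big\{\sum_{|u|=k}c_ua^u:\ c_u\in\ZZ,\ |c_u|\leq RN_u^{1/p}\Big\},$$
and $\Gamma_k=\Gamma_k(1)$. The {\it $\ell^p$ height} of $a$ is
$$\gamma_p=\liminf_{k\to\infty}k^{-D}\log|\Gamma_k|.$$
\end{definition}

We shall see that $0<\gamma_p<\infty$, and that for $D=1$ it is a classical height from number theory.

For real weights and i.i.d.\ continuous summands, Shannon's entropy power inequality says that the differential entropy of $a\cdot X$ exceeds that of $X$ by at least $\frac12\log\sum_ia_i^2$. The weights cause no difficulty there, because differential entropy obeys a scaling law. Discrete entropy does not change under scaling, and Yu and Johnson \cite{YJ} singled out the lack of a scaling law as the main obstacle to a discrete theory. They replaced multiplication by $\sqrt\alpha$ with R\'enyi's thinning $T_\alpha$, and proved
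$$H(T_\alpha X+T_{1-\alpha}Y)\geq\alpha H(X)+(1-\alpha)H(Y)$$
for independent ultra-log-concave $X$ and $Y$. The Shepp--Olkin conjecture, which motivated them, was later proved by Hillion and Johnson \cite{HJ}. The thinned entropy power inequality that they proposed turned out to be false \cite{JY}.

A second line of work drops all shape conditions, and asks instead that the entropy be large.

\begin{theorem}[Tao \cite{Tao}, Liu \cite{Liu}]
\label{thm1}
For i.i.d.\ finitely supported random variables in a torsion-free abelian group, as $H(X_1)\to\infty$,
$$H(X_1+\cdots+X_n)\geq H(X_1)+\tfrac12\log n-o(1).$$
\end{theorem}

Tao proved the case $n=2$. The general case follows from Liu's proof of Tao's monotonicity conjecture. Wang \cite{Wang} treats two summands with different distributions. These bounds do not detect weights. If the summands may have different distributions, the weights can simply be absorbed into them. For identically distributed summands, on the other hand, the weights matter a great deal. Entropies of weighted sums arise, for instance, in the study of interference channels \cite{WSV} and polar codes \cite{ALM}.

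Our main result determines the least possible entropy gain for every choice of weights.

\begin{theorem}
\label{thm2}
With $X$ ranging over all discrete random variables,
\begin{equation}
\label{main}
\liminf_{H(X)\to\infty}\frac{H(a\cdot X)-H(X)}{H(X)^{1-1/D}}=D\gamma_2^{1/D}.
\end{equation}
\end{theorem}

Equivalently, $H(a\cdot X)^{1/D}\geq H(X)^{1/D}+\gamma_2^{1/D}-o(1)$, and no larger constant will do. The constant is explicit at both ends of the range $1\leq D\leq n$.

\begin{proposition}
\label{prop1}
\begin{enumerate}
\item Let $D=1$, and scale $a$ so that its entries lie in the number field $F$. Let $\mathfrak a$ be the fractional ideal they generate, with norm ${\rm N}(\mathfrak a)$. Then
$$\gamma_p=\sum_{\sigma:F\to\CC}\log\|\sigma(a)\|_p-\log{\rm N}(\mathfrak a).$$
\item If $D=n$, then
$$\gamma_p=\frac{1}{p\,(n-1)!}\Big(\frac12+\frac13+\cdots+\frac1n\Big).$$
\end{enumerate}
\end{proposition}

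Two features of Theorem \ref{thm2} deserve comment. The first is that it shows what replaces the scaling law. For coprime integer weights the least gain is $\frac12\log\sum_ia_i^2$, exactly as in the continuous case. For algebraic weights, each complex embedding contributes a copy of Shannon's constant, and the prime ideals contribute a correction. For transcendental ratios the gain is unbounded. As an example, consider
$$H(\sqrt\alpha X_1+\sqrt{1-\alpha}X_2)-H(X).$$
If $\alpha=r/s$ in lowest terms and $r(s-r)$ is not a square, the sharp lower bound is $\log s-o(1)$. If $\alpha$ is transcendental, it is $(1-o(1))\sqrt{H(X)}$.

The second feature is that the proof extends to dependent summands, with the $\ell^1$ height in place of the $\ell^2$ height. Let $H^*(a,X)$ be the supremum of $H(\sum_ia_iX_i)$ over all joint distributions in which each $X_i$ is distributed as $X$.

\begin{theorem}
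\label{thm3}
With $X$ ranging over all discrete random variables,
$$\liminf_{H(X)\to\infty}\frac{H^*(a,X)-H(X)}{H(X)^{1-1/D}}=D\gamma_1^{1/D}.$$
\end{theorem}

\begin{corollary}
\label{coro}
For finite sets $A\subset\CC$, as $|A|\to\infty$,
$$\log\frac{|a_1A+\cdots+a_nA|}{|A|}\geq\big(D\gamma_1^{1/D}-o(1)\big)(\log|A|)^{1-1/D},$$
and the constant is best possible. In particular, for transcendental $\lambda$,
$$|A+\lambda A|\geq|A|\exp\big((\sqrt2-o(1))\sqrt{\log|A|}\big),$$
and $\sqrt2$ cannot be increased.
\end{corollary}

The case $D=1$ of Corollary \ref{coro} is known. It is due to Bukh \cite{Bukh} for integer weights, to Krachun and Petrov \cite{KP} for $A+\lambda A$ with $\lambda$ an algebraic integer, and to Conlon and Lim \cite{CL2} in general. For transcendental $\lambda$, Conlon and Lim \cite{CL1} proved $|A+\lambda A|\geq|A|e^{c\sqrt{\log|A|}}$ for some $c>0$, which matches a construction of Konyagin and {\L}aba \cite{KL} up to the value of $c$. Corollary \ref{coro} gives one proof for all weights, with the exact exponent and constant in every dimension.

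Section II deals with heights and almost periods. Theorems \ref{thm2} and \ref{thm3} are proved in Sections III and IV, and Section V lists some questions that remain.

\section{Preliminary observations}
Nothing changes if all weights are multiplied by the same number, so we take $a_1=1$. Implied constants may depend on $a$.

For the lower bounds we may assume that $X$ has finite support in $F$. Indeed, let $\tilde X=X1_{\{X\in A\}}$, with $A$ finite and increasing to the support. Then $H(X-\tilde X)\to0$, so $H(\tilde X)$, $H(a\cdot\tilde X)$ and $H^*(a,\tilde X)$ converge to the corresponding quantities for $X$. Next, apply an $F$-linear map $\CC\to F$ that is injective on the finite support. This preserves the entropy of $X$ and cannot increase that of a weighted sum.

\subsection{Heights}
Since $N_u$ counts the words with letter counts $u$, we have $N_{u+v}\geq N_uN_v$. Hence $\Gamma_k\subset\Gamma_{k+1}$. As $\binom{2j}{j}\geq2^j$, also $(a_1a_2)^j\Gamma_k(R)\subset\Gamma_{k+2j}$ when $2^{j/2}\geq R$. Thus
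\begin{equation}
\label{radius}
|\Gamma_k(R)|\leq|\Gamma_{k+O(\log R)}|,\qquad R\geq2.
\end{equation}

To see that $\gamma_p<\infty$, let $x=(x_1,\ldots,x_{D-1})$ be a transcendence basis of $F$. Fix a basis of $F$ over $\QQ(x)$ containing $1$, and a nonzero $Q\in\ZZ[x]$ such that multiplication by each $Qa_i$ has its matrix over $\ZZ[x]$. For $s\in\Gamma_k$, the coordinates of $Q^ks$ are integer polynomials of degree $O(k)$ with coefficients of size $e^{O(k)}$. So $\log|\Gamma_k|=O(k^D)$.

Positivity follows from Proposition \ref{prop1}. For $D=1$, note that $\|\sigma(a)\|_p>1$ and ${\rm N}(\mathfrak a)\leq1$. For $D>1$, keep only $a_1$ and $D-1$ algebraically independent weights, and use Part (2).

\begin{IEEEproof}[Proof of Proposition \ref{prop1}]
If $D=n$, the monomials $a^u$ of degree $k$ are linearly independent over $\QQ$. Then $\log|\Gamma_k|=p^{-1}\sum_{|u|=k}\log N_u+O(k^{n-1})$. There are $(1+o(1))k^{n-1}/(n-1)!$ terms, and $\log N_u=kH(u/k)+O(\log k)$. The mean entropy of a uniformly chosen probability vector of length $n$ is $\frac12+\cdots+\frac1n$. This proves Part (2).

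Now let $D=1$, and let $\gamma$ be the claimed value. By the product formula it is unchanged when we scale to $a_1=1$. Put
$$B_k(R)=\{x\in\mathfrak a^k:\ |\sigma(x)|\leq R\|\sigma(a)\|_p^k\mbox{ for all }\sigma\}.$$
The number of points of a fractional ideal $I$ with $|\sigma(x)|\leq r_\sigma$ for all $\sigma$, where $r_{\bar\sigma}=r_\sigma$, is $\max(1,\prod_\sigma r_\sigma/{\rm N}(I))$ up to factors depending only on $F$ \cite[Ch.~V]{Lang}. Hence $\log|B_k(R)|=k\gamma+O(\log2R)$. By the multinomial theorem,
\begin{equation}
\label{multi}
\frac{\|\sigma(a)\|_p^k}{(k+1)^n}\leq\max_{|u|=k}N_u^{1/p}|\sigma(a^u)|\leq\|\sigma(a)\|_p^k.
\end{equation}
The upper bound gives $\Gamma_k\subset B_k((k+1)^n)$, so $\gamma_p\leq\gamma$.

Conversely, fix positive integers $l,m$ such that the integer span of the monomials of degree $l$ contains $m$ times the ring of integers of $F$. Let $x\in B_k(1)$. Then $mx=P(a)$ for an integer form $P$ of degree $k+l$.

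Split $x$ into its components in $F\otimes\RR$, which is a product of copies of $\RR$ and $\CC$. By (\ref{multi}), each component is $a^uy$ for some $|u|=k$ and some $y\in F\otimes\RR$ of size at most $(k+1)^nN_u^{1/p}$. The monomials of degree $l$ span $F\otimes\RR$. So $mx=Q(a)$ in $F\otimes\RR$, for a real form $Q$ of degree $k+l$ whose coefficient at each $v$ is at most $k^{O(1)}N_v^{1/p}$ in size.

The difference $P-Q$ is a real combination of integer forms vanishing at $a$. These forms generate a finitely generated homogeneous ideal. Therefore $P-Q=\sum_jt_jG_j$, with $k^{O(1)}$ terms, where $t_j\in\RR$ and each $G_j$ is a monomial times one of a fixed set of integer generators. The integer form
$$P-\sum_j\lfloor t_j\rfloor G_j=Q+\sum_j(t_j-\lfloor t_j\rfloor)G_j$$
shows that $mx\in\Gamma_{k+l}(k^{O(1)})$. By (\ref{radius}), $\gamma_p\geq\gamma$.
\end{IEEEproof}

\subsection{Almost periods}
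From now on random variables take finitely many values. If $Y$ is $F$-valued and $T$ is any side information, let $\tau_{Y|T}(z)$ be the total variation distance between $(Y,T)$ and $(Y+z,T)$. This function of $z\in F$ has three elementary properties:
\begin{enumerate}
\item it is even and subadditive;
\item $\tau_{bY|T}(bz)=\tau_{Y|T}(z)$ for $b\neq0$;
\item it does not increase if we add to $Y$ a variable that is independent of $Y$ given $T$.
\end{enumerate}
We think of $z$ as an almost period when $\tau_{Y|T}(z)$ is small.

Given a pair $(X,T)$, take i.i.d.\ copies $(X_i,T_i)$, let $S_M=X_1+\cdots+X_M$, and write
$$h_M=H(S_M|T_1,\ldots,T_M),\qquad\tau_M=\tau_{S_M|T_1,\ldots,T_M}.$$
Clearly $h_M$ is nondecreasing. Let $X'$ be a copy of $X$ that is independent of $X$ given $T$. The first part of the next lemma is a standard argument from the entropy theory of random walks \cite{KV}.

\begin{lemma}
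\label{lem1}
\begin{enumerate}
\item $E\tau_M(X-X')\leq\sqrt{2h_M/M}$.
\item If $W$ is finite and $\Pr(X-X'\in W)\geq1/2$, then $\log|W|\geq3h_1-2h_2-3\log2$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
We have $h_0=0$ and
$$h_{M+1}-h_M=I(X;X+S_M|T,T_1,\ldots,T_M).$$
By data processing this is nonincreasing in $M$, so it is at most $h_M/M$. Let $P_x$ be the law of $(x+S_M,T_1,\ldots,T_M)$, and $\bar P_T=E[P_X|T]$. By Pinsker's inequality, the expected total variation distance from $P_X$ to $\bar P_T$ is at most $\sqrt{h_M/(2M)}$. The same holds for $P_{X'}$, and Part (1) follows.

For Part (2), choose a function $x_T$ of $T$ such that $X-x_T\in W$ with probability at least $1/2$. Let $B$ be the indicator of this event. Let the random variable $U$ be the entropy of the conditional law of $X$ given $(T,B)$. Then $EU\geq h_1-\log2$, and $U\leq\log|W|$ when $B=1$. Conditioning both summands of $S_2$ in this way gives
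$$h_2\geq E\max(U_1,U_2)\geq EU+\tfrac12(EU-\log|W|)^+.$$
Hence $\log|W|\geq3EU-2h_2$.
\end{IEEEproof}

Next we show that many almost periods force large entropy. The device of counting values of a valuation comes from the theory of Newton--Okounkov bodies \cite{KK}, and in its arithmetic form from Yuan \cite{Yuan}.

\begin{proposition}
\label{prop2}
There are constants $C\geq1$ and $l$, depending only on $a$, with the following property. Let $p\in\{1,2\}$ and $k\geq l$, and let $W\subset F$ be finite with $|W|\geq2$. If $\tau_{Y|T}(sw)\leq\eta$ for all $s\in\Gamma_k(C)$ and $w\in W$, then
$$H(Y|T)\geq(1-C\eta)\Big((\log|W|)^{\frac1D}+(\log|\Gamma_{k-l}|)^{\frac1D}\Big)^D.$$
\end{proposition}
\begin{IEEEproof}
With $x$ a transcendence basis, send a nonzero polynomial in $\QQ[x]$ to its lexicographically least exponent, followed by the $2$-adic valuation of the corresponding coefficient. This defines a valuation on $\QQ(x)$ with value group $\ZZ^D$ and a residue field of two elements. It extends to the finite extension $F$, with finite ramification index and residue degree. So $F$ has a valuation $\nu$ with a finite residue field, of size $q$ say, and with an ordered value group that we identify, as a group, with $\ZZ^D$.

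For $d\in\ZZ^D$, the additive group $F_{>d}=\{z:\nu(z)>d\}$ has index $q$ in $F_{\geq d}=\{z:\nu(z)\geq d\}$. For a finite nonempty $B\subset F$, let $V(B)$ be the set of valuations of nonzero differences of elements of $B$. Then
\begin{equation}
\label{count}
|B|\leq q^{|V(B)|}.
\end{equation}
Indeed, if $d=\min V(B)$, then $B$ splits into at most $q$ classes modulo $F_{>d}$, and we apply induction to each class.

Fix a finite set $\mathcal R$ that contains representatives of all classes of $F_{\geq e}/F_{>e}$, for every $e\in\{0,1\}^D$. Clearing denominators, choose $z_0\neq0$ and $l$ such that each element of $z_0\mathcal R$ is the value at $a$ of an integer form of degree $l$. Since $N_{u+v}\geq N_u$, for $C$ large enough we have
$$z_0\mathcal R(\Gamma_{k-l}-\Gamma_{k-l})\subset\Gamma_k(C).$$
Multiply by differences of elements of $W$. We find that for every $d$ in
$$\Lambda=\nu(z_0)+V(W)+V(\Gamma_{k-l})+\{0,1\}^D,$$
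each class of $F_{\geq d}/F_{>d}$ contains some $z$ with $\tau_{Y|T}(z)\leq2\eta$.

For such $d$, let $f$ be the pmf of $(Y\bmod F_{>d},T)$, and let $\bar f$ be its average over the $q$ shifts by these classes. Then $\|f-\bar f\|_1\leq4\eta$ and $f\leq q\bar f$. So the relative entropy of $f$ with respect to $\bar f$ is at most $\sum(f-\bar f)^2/\bar f\leq4q\eta$. This says that
$$H(Y\bmod F_{>d}|T)-H(Y\bmod F_{\geq d}|T)\geq\log q-4q\eta.$$
All these subgroups form a chain. Summing over $d\in\Lambda$ therefore gives $H(Y|T)\geq(\log q-4q\eta)|\Lambda|$.

Finally, the Brunn--Minkowski inequality, applied to the sets $V(W)+[0,1]^D$ and $V(\Gamma_{k-l})+[0,1]^D$, yields
$$|\Lambda|^{1/D}\geq|V(W)|^{1/D}+|V(\Gamma_{k-l})|^{1/D}.$$
The result follows from (\ref{count}), on taking $C\geq4q/\log q$.
\end{IEEEproof}

\section{Proof of Theorem \ref{thm2}}
The plan is to apply the operation $X\mapsto a\cdot X$ many times. If the first application gains too little entropy then, after suitable conditioning, so does every later one. But the final sum has many almost periods, and this contradicts Proposition \ref{prop2}.

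For i.i.d.\ copies $(X_i,T_i)$ of a pair $(X,T)$, define
$$\Phi(X|T)=H\Big(\sum_ia_iX_i\,\Big|\,T_1,\ldots,T_n\Big).$$
Then $\Phi(X|T)\geq H(X|T)$, and $\Phi(bX|T)=\Phi(X|T)$ for $b\neq0$.

\begin{lemma}
\label{lem2}
Let $X$ and $Y$ be independent given $T$, and let $S=X+Y$. Then
\begin{align}
\label{fibH}
H(S|T)+H(X|T,S)&=H(X|T)+H(Y|T),\\
\label{fibPhi}
\Phi(S|T)+\Phi(X|T,S)&\leq\Phi(X|T)+\Phi(Y|T).
\end{align}
\end{lemma}
\begin{IEEEproof}
Both sides of (\ref{fibH}) equal $H(X,Y|T)$. For (\ref{fibPhi}), take i.i.d.\ copies $(X_i,Y_i,T_i)$. The left side is at most the entropy of the pair $(\sum a_iS_i,\sum a_iX_i)$ given all the $T_i$. This pair is in bijection with $(\sum a_iX_i,\sum a_iY_i)$.
\end{IEEEproof}

Inequalities of this type, applied to a minimizer, are used by Geng and Nair \cite{GN} and by Gowers, Green, Manners and Tao \cite{GGMT}. Step 1 below is an entropic version of Petridis's proof of Pl\"unnecke's inequality \cite{Pet}.

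\begin{IEEEproof}[Proof of Theorem \ref{thm2}]
Take $p=2$, and suppose that the left side of (\ref{main}) is smaller than the right. Then there are constants $0<\beta_0<\beta<D\gamma_2^{1/D}$, and a sequence of variables $X$ with $H=H(X)\to\infty$, such that
$$\Phi(X)\leq H+\beta_0H^{1-1/D}.$$
Fix $\epsilon>0$. Limits are taken along this sequence, and implied constants may depend on the fixed parameters. Put
\begin{equation}
\label{param}
\begin{gathered}
\rho=1+\beta H^{-1/D},\quad k=\lfloor\epsilon H^{1/D}\rfloor,\quad M=k^{2n+D+6},\\
M'=(k+1)M,\quad j=\lceil\log_2M'\rceil,\quad J=M'n^k+n^{2j}.
\end{gathered}
\end{equation}

{\it Step 1: choice of the conditioning.}
Write $\Delta(Y|T)=\Phi(Y|T)-\rho H(Y|T)$ and $\delta=(\beta-\beta_0)H^{1-1/D}$. Let $c$ be the infimum of $\Delta(X|T)$ over all side information $T$. It is finite, and constant $T$ shows that $c\leq\Delta(X)\leq-\delta$. Choose $T_*$ with
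$$\Delta(X|T_*)\leq\min(c+\delta/J,\,-\delta).$$
From now on $h_M$, $\tau_M$ and $X'$ refer to the pair $(X,T_*)$. Since $\Delta(X|T_*)\geq-(\rho-1)h_1$, we have
\begin{equation}
\label{large}
(1-\beta_0/\beta)H\leq h_1\leq H.
\end{equation}

Let $(\xi_i,T_i)$ be i.i.d.\ copies of $(X,T_*)$, and let $T$ be the list of the $T_i$. We claim that every sum $Y=\sum_ib_i\xi_i$, with at most $J$ terms and nonzero $b_i\in F$, satisfies
\begin{equation}
\label{petridis}
\Delta(Y|T)\leq0.
\end{equation}
Let $Y_i$ be the $i$th partial sum. By Lemma \ref{lem2} and scale invariance,
\begin{align*}
\Delta(Y_i|T)&\leq\Delta(Y_{i-1}|T)+\Delta(\xi_i|T)-\Delta(\xi_i|T,Y_i)\\
&\leq\Delta(Y_{i-1}|T)+(c+\delta/J)-c.
\end{align*}
As $\Delta(Y_1|T)\leq c+\delta/J$, we get $\Delta(Y|T)\leq c+\delta\leq0$.

{\it Step 2: iteration.}
Replace such a pair $(Y,T)$ by the weighted sum of $n$ independent copies of $Y$, keeping all the copies of $T$. This gives a sum of the same type with $n$ times as many terms. By (\ref{petridis}), the conditional entropy grows by a factor of at most $\rho$.

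First do this $2j$ times, starting from $(X,T_*)$. The result has $\binom{2j}{j}\geq M'$ terms with coefficient $(a_1a_2)^j$. Since $j=O(\log k)$ and $\rho-1=O(1/k)$,
\begin{equation}
\label{start}
h_2\leq h_M\leq h_{M'}\leq\rho^{2j}h_1=(1+o(1))h_1.
\end{equation}

Next do it $k$ times, starting from $S_M$. The result is $Y=\sum_{|u|=k}a^uS^{(u)}$, where the $S^{(u)}$ are independent sums of $MN_u$ copies of $X$. It satisfies
\begin{equation}
\label{upper}
H(Y|T)\leq\rho^kh_M\leq(e^{\beta\epsilon}+o(1))h_1.
\end{equation}
In particular $h_{MN_u}\leq H(Y|T)=O(k^D)$. By the three properties of $\tau$, for all $s\in\Gamma_k(C)$ and $w\in F$,
$$\tau_{Y|T}(sw)\leq\eta(w):=C\sum_{|u|=k}\sqrt{N_u}\,\tau_{MN_u}(w).$$
Part (1) of Lemma \ref{lem1} gives
\begin{equation}
\label{small}
E\eta(X-X')=O\big(k^n\sqrt{k^D/M}\big)=o(1).
\end{equation}

{\it Step 3: the contradiction.}
Let $W$ consist of the points $w$ in the support of $X-X'$ with $\eta(w)\leq2E\eta(X-X')$. By Markov's inequality, $\Pr(X-X'\in W)\geq1/2$. Part (2) of Lemma \ref{lem1}, with (\ref{large}) and (\ref{start}), shows that $\log|W|\geq(1-o(1))h_1$. Also $k\geq(1-o(1))\epsilon h_1^{1/D}$. Proposition \ref{prop2} now gives
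$$H(Y|T)\geq(1-o(1))\big(1+\epsilon\gamma_p^{1/D}\big)^Dh_1.$$
Comparing with (\ref{upper}), we obtain $e^{\beta\epsilon/D}\geq1+\epsilon\gamma_2^{1/D}$. Letting $\epsilon\to0$ yields $\beta\geq D\gamma_2^{1/D}$, a contradiction.

{\it Step 4: sharpness.}
Let $Z_0$ be a uniform random sign, and let $Z_{k+1}=a\cdot Z_k$. Then $Z_k=\sum_{|u|=k}c_ua^u$, where the $c_u$ are independent sums of $N_u$ signs. In particular $H(Z_k)\to\infty$.

By Hoeffding's inequality, $Z_k\in\Gamma_k(k)$ except with probability at most $2(k+1)^ne^{-k^2/2}$. The logarithm of the size of its support is $k^{O(1)}$. Hence $H(Z_k)\leq\log|\Gamma_k(k)|+O(1)$.

Put $x_k=H(Z_k)^{1/D}$. By (\ref{radius}) and the monotonicity of $\Gamma_k$,
$$\liminf_k(x_{k+1}-x_k)\leq\liminf_kx_k/k\leq\gamma_2^{1/D}.$$
Along a subsequence, therefore, $(x_{k+1}^D-x_k^D)/x_k^{D-1}\leq D\gamma_2^{1/D}+o(1)$. This completes the proof of (\ref{main}).
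\end{IEEEproof}

\section{Proof of Theorem \ref{thm3}}
To reach the $\ell^1$ height, the $n$ copies used in the iteration must share their summands, so that coefficients add instead of variances. The sharing has to be compatible with the side information. We arrange this by using only stationary couplings.

Fix $k\geq1$, and let $G=(\ZZ/(k+1)\ZZ)^n$, with standard generators $e_1,\ldots,e_n$. The multi-indices $u$ with $|u|\leq k$ give distinct elements of $G$. A {\it background} is a random variable $T$, with values in a finite set on which $G$ acts, such that $gT$ has the same law as $T$ for all $g\in G$.

Suppose that $X$ has conditional law $\mu_t$ given $T=t$. An {\it extension} of $X$ over $T$ is a family $(X_g)_{g\in G}$, jointly distributed with $T$, such that
\begin{enumerate}
\item given $T$, each $X_g$ has law $\mu_{gT}$;
\item the law of $(g'T,(X_{g+g'})_{g\in G})$ does not depend on $g'$.
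\end{enumerate}
One example, the {\it independent extension}, has the $X_g$ independent given $T$. Define
$$\Phi^*(X|T)=\max H\Big(\sum_ia_iX_{e_i}\,\Big|\,T\Big),$$
where the maximum is over the compact set of extensions. This quantity is scale invariant, and the independent extension shows that $\Phi^*(X|T)\geq H(X|T)$.

\begin{lemma}
\label{lem3}
Let $X$ and $Y$ be independent given a background $T$, and let $S=X+Y$. There is a background $T'$, jointly distributed with $X$, such that $H(X|T')=H(X|T,S)$, $\Phi(X|T')=\Phi(X|T,S)$ and
$$\Phi^*(S|T)+\Phi^*(X|T')\leq\Phi^*(X|T)+\Phi^*(Y|T).$$
\end{lemma}
\begin{IEEEproof}
Take an optimal extension $(S_g)$ of $S$ over $T$, and let $T'=(T,(S_g))$. This is a background under the action in Condition (2). Given $T'=(t,(s_g))$, let $X$ have its conditional law given $T=t$ and $S=s_0$. The marginal law of $X$ is unchanged, and the two equalities hold.

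Now take an optimal extension $(X_g)$ of $X$ over $T'$. Given $T=t$, the pair $(X_g,S_g)$ has the law of $(X,S)$ given $T=gt$. So $(X_g)$ and $(Y_g)=(S_g-X_g)$ are extensions of $X$ and $Y$ over $T$. The left side of the inequality is at most the entropy of $(\sum a_iS_{e_i},\sum a_iX_{e_i})$ given $T$. This equals the entropy of $(\sum a_iX_{e_i},\sum a_iY_{e_i})$ given $T$, which is at most the right side.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{thm3} and Corollary \ref{coro}]
Take $p=1$. Suppose that
$$H^*(a,X)\leq H+\beta_0H^{1-1/D}$$
along a sequence with $H=H(X)\to\infty$, where $0<\beta_0<\beta<D\gamma_1^{1/D}$. Fix $\kappa\in(0,1)$ such that $\beta_1=\beta/(1-\kappa)<D\gamma_1^{1/D}$. Fix $\epsilon>0$, and use the parameters (\ref{param}).

{\it Step 1: choice of the conditioning.}
For backgrounds $T$, we now define
$$\Delta(Y|T)=(1-\kappa)\Phi^*(Y|T)+\kappa\Phi(Y|T)-\rho H(Y|T).$$
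For a constant background, both $\Phi^*(X)$ and $\Phi(X)$ are at most $H^*(a,X)$. So $\Delta(X)\leq-\delta$, with $\delta$ as before. Let $c$ be the infimum of $\Delta(X|T)$ over backgrounds, and choose $T_*$ as in Section III. Then (\ref{large}) holds. Let $\mu_t$ be the law of $X$ given $T_*=t$.

Let $T=(T_m)$ be a finite list of independent copies of $T_*$, with $G$ acting on each. Call $\xi$ an {\it atom} if its law given $T$ is $\mu_{gT_m}$, for some fixed $g$ and $m$. An atom is distributed as $X$, and satisfies $H(\xi|T)=h_1$ and $\Phi(\xi|T)=\Phi(X|T_*)$. Because $G$ is abelian, an extension of $\xi$ over $T$ is also an extension over $gT_m$. Conditioning reduces entropy, so $\Phi^*(\xi|T)\leq\Phi^*(X|T_*)$. Thus $\Delta(\xi|T)\leq c+\delta/J$.

Consider a sum $Y=\sum_ib_i\xi_i$ of at most $J$ atoms that are independent given $T$, with nonzero $b_i\in F$. Lemmas \ref{lem2} and \ref{lem3} give backgrounds $T_i'$ such that the partial sums satisfy
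$$\Delta(Y_i|T)\leq\Delta(Y_{i-1}|T)+\Delta(\xi_i|T)-\Delta(\xi_i|T_i').$$
Since $\Delta(\xi_i|T_i')\geq c$, we again obtain $\Delta(Y|T)\leq0$. Both $\Phi^*$ and $\Phi$ are at least the entropy, and so
\begin{align}
\label{dep}
\Phi^*(Y|T)&\leq(1+\beta_1H^{-1/D})H(Y|T),\\
\label{ind}
\Phi(Y|T)&\leq(1+\kappa^{-1}\beta H^{-1/D})H(Y|T).
\end{align}
The argument for (\ref{start}), using (\ref{ind}), shows that $h_2\leq h_M\leq h_{M'}\leq(1+o(1))h_1$.

{\it Step 2: iteration.}
Take $M'$ copies $T_{b,m}$ of $T_*$, indexed by $0\leq b\leq k$ and $1\leq m\leq M$. For a word $\omega$ in the letters $1,\ldots,n$, let $[\omega]\in\ZZ_+^n$ be its vector of letter counts. For $0\leq r\leq k$ define $Y^r=\sum_{b,m}Y^r_{b,m}$, where
$$Y^r_{b,m}=\sum_{|v|=\min(r,b)}\ \sum_{\omega}N_v\,a^{v+[\omega]}\,\xi_{b,m,v,\omega}.$$
Here $\omega$ runs over the words of length $r-|v|$. Given $T$, the atoms are independent, and $\xi_{b,m,v,\omega}$ has law $\mu_{gT_{b,m}}$ with $g=v+[\omega]$. Each $Y^r$ has at most $M'n^k\leq J$ terms, and $H(Y^0|T)=h_{M'}$.

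We claim that $H(Y^{r+1}|T)\leq\Phi^*(Y^r|T)$ for $r<k$. To prove it, we give each $Y^r_{b,m}$ an extension $(Y_g)$ such that $\sum_ia_iY_{e_i}$ has the same conditional law as $Y^{r+1}_{b,m}$.
\begin{itemize}
\item If $r\geq b$, take the independent extension. The $i$th copy appends the letter $i$ to each word.
\item If $r<b$, let the variables $\xi_g$, $g\in G$, be independent given $T$, with laws $\mu_{gT_{b,m}}$. Take $Y_g=\sum_{|v|=r}N_va^v\xi_{g+v}$. Pascal's rule $N_u=\sum_{i:u_i>0}N_{u-e_i}$ gives
$$\sum_ia_iY_{e_i}=\sum_{|u|=r+1}N_ua^u\xi_u.$$
\end{itemize}
Take these extensions independently given $T$, and add them over $(b,m)$. This proves the claim. By (\ref{dep}), the sum $Y=Y^k$ satisfies
$$H(Y|T)\leq(e^{\beta_1\epsilon}+o(1))h_1.$$

It remains to find almost periods of $Y$. For $|u|=k$, choose a coordinatewise increasing chain $0=v_0,v_1,\ldots,v_k=u$ with $|v_b|=b$. For each $b$, the sum $Y$ contains $M$ atoms with coefficient $N_{v_b}a^u$, one for each $m$. Their laws are determined by the variables $uT_{b,m}$, which are independent copies of $T_*$. Hence
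$$\tau_{Y|T}(N_{v_b}a^uw)\leq\tau_M(w).$$
Now $N_{v_0}=1$ and $1\leq N_{v_{b+1}}/N_{v_b}\leq k$. By repeated division, every integer of size at most $CN_u$ can be written as $\sum_bc_bN_{v_b}$, with integers $c_b$ satisfying $\sum_b|c_b|\leq C+k^2$. So for all $s\in\Gamma_k(C)$,
$$\tau_{Y|T}(sw)\leq\eta(w):=(k+1)^n(C+k^2)\tau_M(w).$$
By Lemma \ref{lem1}, $E\eta(X-X')=O(k^{n+2}\sqrt{k^D/M})=o(1)$, as in (\ref{small}).

{\it Step 3: the contradiction.}
Step 3 of Section III now applies with $p=1$, and gives $e^{\beta_1\epsilon/D}\geq1+\epsilon\gamma_1^{1/D}$. For small $\epsilon$ this contradicts the choice of $\beta_1$. The lower bound in Theorem \ref{thm3} follows. So does that in Corollary \ref{coro}, because for $X$ uniform on $A$,
\begin{equation}
\label{sets}
H^*(a,X)\leq\log|a_1A+\cdots+a_nA|.
\end{equation}

{\it Step 4: sharpness.}
By Pascal's rule, $a_1\Gamma_k+\cdots+a_n\Gamma_k\subset\Gamma_{k+1}$. The numbers $x_k=(\log|\Gamma_k|)^{1/D}$ tend to infinity, and $\liminf(x_{k+1}-x_k)\leq\gamma_1^{1/D}$. So a subsequence of the sets $\Gamma_k$ attains the constant in Corollary \ref{coro}. By (\ref{sets}), the uniform distributions on these sets attain the constant in Theorem \ref{thm3}.
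\end{IEEEproof}

\section{Towards quantitative and matrix versions}
The error terms above are uniform in $X$, but they depend on $a$, and we have not given a rate. Bounds that are uniform in the weights would be useful for channel coding, where the gains are known only approximately. Since $D$ and $\gamma_p$ are highly discontinuous functions of $a$, such bounds would have to involve the degrees and coefficients of the polynomial relations among the weights.

One can also ask for the sharp gain when $X$ takes values in $\QQ^d$ and the weights are matrices that do not commute. Lemma \ref{lem2} remains true in that setting. The identity $\Phi(bX|T)=\Phi(X|T)$, which we used to iterate, does not, so a further idea is needed.

\end{document}
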